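\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Polylogarithmic Approximation of High-Frequency Scattering\\
by Nontrapping Polygons with Hybrid Spaces and ReLU DNNs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the wave scattered by an arbitrary nontrapping polygon can be
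approximated at a cost that is polylogarithmic in the wavenumber $k$ and the
inverse error $1/\eps$. With $N=\ln(k/\eps)$, the Neumann data is captured by a
hybrid numerical-asymptotic space of dimension $\mathcal O(N^2)$, the field is
approximated uniformly by a ReLU network with $\mathcal O(N^5)$ weights, and a
point value can be computed in $\mathcal O(N^7)$ operations. Bounds of the first
kind were previously available for convex polygons and for a special class of
nonconvex ones. The proof writes the solution exactly as a bounded number of
waves carried by the billiard flow, whose amplitudes are analytic and contain
all orders of diffraction.
\end{abstract}

\section{Introduction}

Scattering of a plane wave by an obstacle with corners is a basic model in
acoustics and electromagnetics. Let $O\subset\R^2$ be a finite union of disjoint
closed polygons with connected exterior $\Omega=\R^2\setminus O$. Given $k>0$ and
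$\omega=(\cos\vartheta,\sin\vartheta)$, we seek $u$, of class $H^1$ on bounded
parts of $\Omega$, such that
\begin{equation}\label{eq:problem}
\begin{cases}
\Delta u+k^2u=0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\\
u-\ee^{ik\omega\cdot x}\ \text{ satisfies the Sommerfeld radiation condition.}
\end{cases}
\end{equation}
We are interested in large $k$. Standard discretisations must then resolve the
wavelength, which takes at least of the order of $k^2$ unknowns in the domain or
$k$ on the boundary. For convex polygons, $\mathcal O(\ln^2k)$ unknowns suffice
if the oscillations are built into the basis \cite{HLM}. Whether this remains
true for \emph{general nontrapping polygons} has, to our knowledge, been open;
see \cite{Acta,CHLT}. We answer the question affirmatively.

Our guide is an idea of Laakmann and Petersen \cite{LP}. They observed that a
rough solution of a transport equation is the composition of a rough function of
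few variables with a smooth map given by the characteristic flow. The two
factors can be approximated separately, and a neural network composes them at no
extra cost. For \eqref{eq:problem}, the rough function is $t\mapsto\ee^{ikt}$,
the characteristic flow is the billiard flow, and the smooth map is the length
of a ray.

The obstacle to this programme is that \eqref{eq:problem} has no known finite
solution formula along characteristics. Each vertex sends out new rays, which
reach other vertices, and so on without end. In addition, the usual asymptotics
fail at shadow boundaries, and a shadow boundary may run through further
vertices. We show that nevertheless
\begin{equation}\label{eq:form}
u(x)=\sum_{j=1}^J \mathbf 1_{T_j}(x)\,\ee^{ik\varphi_j(x)}A_j(x)
\end{equation}
holds \emph{exactly}, with $J$ bounded independently of $k$ and $\omega$. Here
$T_j$ is a convex polygon swept by a family of rays, $\varphi_j$ is linear or the
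distance to a mirror image of a vertex, and $A_j$ is analytic and does not
oscillate. Our only geometric assumption is that billiard trajectories have a
bounded number of reflections. The angles are arbitrary, vertices may be
collinear, and all bounds are uniform in $\omega$, including grazing incidence.

\subsection{Applications and relevance}

The results bear on three areas.
\begin{itemize}
\item \emph{Numerical analysis:} We obtain hybrid boundary element spaces for all
nontrapping polygons, with the same number of unknowns as in the convex case. We
also obtain an algorithm whose total cost is polylogarithmic and which involves
no oscillatory quadrature.
\item \emph{Diffraction theory:} Formula \eqref{eq:form} is the sum of an exact
multiple-diffraction series. We prove that this series converges geometrically
at all large real wavenumbers.
\item \emph{Approximation theory:} The solutions of \eqref{eq:problem} are
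singular and highly oscillatory, and their phase structure changes with $O$ and
$\omega$. Small ReLU networks represent all of them.
\end{itemize}

\subsection{Related work}

\subsubsection{Hybrid numerical-asymptotic methods}
These methods multiply piecewise polynomials by oscillatory factors taken from
ray theory; \cite{Acta} is a survey. Convex polygons were treated in \cite{CL}
and, with exponential convergence, in \cite{HLM}. The closest earlier result is
that of Chandler-Wilde, Hewett, Langdon and Twigger \cite{CHLT}. They obtain
$\mathcal O(\ln^2k)$ unknowns for star-like polygons whose re-entrant angles are
right angles and which satisfy a visibility condition, and they leave more
general polygons open. Shadow boundaries are studied in \cite{Hewett}, and a
convex polygon accompanied by small obstacles in \cite{GCLM}. From this
literature we take the goal \eqref{eq:form} and the use of graded meshes for
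analytic amplitudes. For methods that resolve the wavelength, see \cite{GS}.

\subsubsection{Multiple diffraction}
The contour integral for a single wedge is due to Sommerfeld \cite{Sommerfeld},
and the description by diffracted rays to Keller \cite{Keller}. Hannay and Thain
\cite{HT}, adapting work of \v{S}\v{t}ov\'{\i}\v{c}ek \cite{Stovicek}, wrote the
Green function of a system of straight mirrors as a series of iterated
Sommerfeld integrals. Our ansatz is a resummed version of such a series. We know
of no earlier convergence proof for general nontrapping polygons at real
wavenumbers. Repeated diffraction along shadow boundaries is analysed
asymptotically in \cite{BPS}. The passage to a doubled surface is standard. It
is used by Baskin and Wunsch \cite{BW} to prove resolvent estimates for
nontrapping polygons without three collinear vertices. We need neither these
estimates nor that restriction.

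\subsubsection{Approximation by neural networks}
We use the multiplication networks of Yarotsky \cite{Yarotsky} and the emulation
of graded piecewise polynomials, as in \cite{OPS}. Henr\'iquez and Schwab
\cite{HS} proved bounds that are polylogarithmic in $k$, at fixed accuracy, for
the Neumann data of a smooth strictly convex obstacle in the plane.

\subsection{Outline}
Section \ref{sec:nn} collects what we need about networks. In Section
\ref{sec:scat} we describe the characteristics and prove \eqref{eq:form}.
Section \ref{sec:main} contains the three main results, Theorems \ref{thm:hna},
\ref{thm:nn} and \ref{thm:alg}. Section \ref{sec:ext} discusses extensions and
limitations. The appendices treat the integral equation for the amplitudes and
its discretisation.

\subsection{Notation}
We fix a radius $R$ with $O\subset B_R=\{|x|\le R\}$. The letter $C$ denotes
positive constants that depend only on $O$ and $R$, and never on $k$, $\omega$
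or $\eps$. We write $N=\ln(k/\eps)$, and $\mathbf 1_T$ is the indicator function
of $T$.

\section{Neural Networks}\label{sec:nn}

As in \cite{LP}, we allow skip connections.

\begin{definition}
Let $\varrho(t)=\max\{0,t\}$. A \emph{neural network (NN)} $\Phi$ with input
$x_0$ computes $x_l=\varrho(b_l+\sum_{i<l}A_{l,i}x_i)$ for $1\le l<L$ and
returns $\mathrm R(\Phi)(x_0)=b_L+\sum_{i<L}A_{L,i}x_i$. Its \emph{number of
weights} $W(\Phi)$ is the number of nonzero entries of all $A_{l,i}$ and $b_l$.
Complex values are represented by two real ones.
\end{definition}

\subsection{Standard operations on neural networks}

Since $t=\varrho(t)-\varrho(-t)$, every acyclic circuit of affine maps and ReLUs
is a NN of the same size, up to an absolute factor. Hence sizes add, up to that
factor, when any number of NNs are composed or run in parallel. Clipping to an
interval and the median of a bounded number of values are exact operations of
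bounded size. For $b\ge1$, the following can be done with $\mathcal O(b)$
weights.
\begin{itemize}
\item Two numbers in $[-2^b,2^b]$ can be multiplied with error $2^{-b}$. This is
\cite[Proposition 3]{Yarotsky} after rescaling.
\item The function $\dist(t,2\pi\Z)$ can be computed exactly on $[-2^b,2^b]$, by
composing $\mathcal O(b)$ hat functions.
\end{itemize}

\subsection{Approximation of analytic functions}

\begin{lemma}\label{lem:graded}
Let $q\in\{1,2\}$, $b\in\mathbb N$ and $\Lambda\ge1$. Let $Q$ be a product of $q$
compact intervals $Q_i$ of length at most $\Lambda$. Suppose that, for every
$y\in Q$, the function $f$ is holomorphic and bounded by $2^b$ on the polydisc
about $y$ with radii $(2^{-b}+\dist(y_i,\partial Q_i))/\Lambda$. Then $f$ can be
approximated uniformly on $Q$ with error $2^{-b}$
\begin{itemize}
\item[(i)] by a piecewise polynomial of degree at most $b+1$ in each variable, on
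a tensor grid that is independent of $f$ and has $\mathcal O(b)$ intervals per
axis;
\item[(ii)] by a NN with $\mathcal O(b^{2q+1})$ weights.
\end{itemize}
The implied constants depend only on $\Lambda$.
\end{lemma}

\begin{proof}
Grading geometrically towards the endpoints, we choose $\mathcal O(b)$ knots in
$Q_i$ such that the neighbours of each knot lie within a quarter of the radius
belonging to it. By Cauchy's estimates, the Taylor polynomial of degree $b+1$ in
each variable at a grid point has error at most $2^{-b}/4$ on the adjacent
cells. This proves (i).

For (ii), blend these $\mathcal O(b^q)$ polynomials with the tensor-product hat
functions of the grid. Write each polynomial in variables scaled by the quarter
radii and clipped to $[-1,1]$. Its $\mathcal O(b^q)$ coefficients are then at
most $2^b$, and each monomial arises from an earlier one by one multiplication.
We perform all multiplications with error $2^{-b'}$, where $b'$ is a large
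multiple of $b$, and clip each monomial to $[-1,1]$. The errors then add up to
less than $2^{-b}/2$, and each multiplication takes $\mathcal O(b)$ weights.
\end{proof}

\section{Scattering by Polygons}\label{sec:scat}

A billiard trajectory in $\Omega$ is reflected at the sides and ends if it meets
a vertex. Throughout, we make the following nontrapping assumption.
\begin{itemize}
\item[(H)] There is $M\in\mathbb N$ such that no billiard trajectory has more
than $M$ reflections.
\end{itemize}
For example, every polygon that is star-shaped with respect to $0$ satisfies
(H). Indeed, $x\cdot\dot x$ grows at unit rate between reflections and does not
decrease at them, so the length of a trajectory inside $B_R$ is bounded. A
sufficiently short piece of a trajectory meets at most two adjacent sides, and
has a bounded number of reflections by unfolding the wedge between them.

\subsection{Characteristics}

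Glue two copies of $\overline\Omega$ along $\partial\Omega$. The result is a flat
surface $X$ with an upper and a lower sheet; we write $x^\pm$ for the two copies
of $x$. We orient $X$ so that the upper sheet has the orientation of the plane.
A vertex $v$ becomes a cone point, whose total angle $\Theta_v\in(0,4\pi)$ is
twice the angle of $\Omega$ at $v$. Let $X^\circ$ be $X$ without the cone
points. Geodesics in $X^\circ$ are lifts of billiard trajectories, or they run
along a side.

The directions at $v$ form the circle $\R/\Theta_v\Z$. A \emph{ray}
$\rho=(v,\theta_\rho)$ is the geodesic that leaves $v$ in direction
$\theta_\rho$, continued until it meets a cone point. If it meets one, we call
it a \emph{connection}. Otherwise it escapes to infinity, by (H). The
\emph{$+$ side} of a ray is its left side, that is, the side of larger $\theta$.

A connection $e$ has a length $\ell_e$. At its endpoint, let $\bar\theta_e$ be
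the direction that points back along $e$. We call $e$ the \emph{$\pm$
predecessor} of a ray $\rho$, and write $e=p_\pm(\rho)$, if $e$ ends where
$\rho$ starts and
\begin{equation}\label{eq:pred}
\bar\theta_e=\theta_\rho\pm\pi\quad\text{modulo }\Theta_v .
\end{equation}
This means that $e$ and $\rho$ form a straight line when seen from their $\pm$
side. The maps $p_\pm$ are partially defined and injective.

\begin{lemma}\label{lem:finite}
There are finitely many connections. Moreover, there is $n\in\mathbb N$ such that
$p_+^n(e)$ and $p_-^n(e)$ are undefined for every connection $e$.
\end{lemma}

\begin{proof}
By unfolding, a connection is determined by its endpoints, its initial sheet,
and the sequence of at most $M$ sides that it crosses. A chain
$e,p_+(e),p_+^2(e),\dots$ of finite length can be shifted slightly to its $+$
side. This gives a geodesic in $X^\circ$ of the same length within distance $1$
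of the convex hull of $O$. By (H) its length is bounded, and so is the number of
connections in the chain. The same argument applies to $p_-$.
\end{proof}

For each $v$ we fix a finite set $\Sigma_v^0$ of directions whose gaps are
smaller than $\pi/2$. We require that it contains $\theta_e$ for all connections
starting at $v$, and $\bar\theta_e\pm\pi$ for all connections ending at $v$.

An \emph{incident ray} of direction $\vartheta'$ is a geodesic that comes from
infinity on the upper sheet with velocity
$\omega'=(\cos\vartheta',\sin\vartheta')$. If an incident ray $j$ ends at $v$, we
define $\bar\theta_j$ as above and admit $j$ as a predecessor in \eqref{eq:pred}.
Let $\Sigma_v$ consist of $\Sigma_v^0$ and all these directions
$\bar\theta_j\pm\pi$. To avoid degenerate cases, we trace the incident rays in a
direction slightly different from $\vartheta$.

\begin{lemma}\label{lem:shift}
For every $\delta\in(0,1)$ and every $\vartheta$ there is $s\in[-\delta,\delta]$
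such that the following holds for $\vartheta'=\vartheta-s$. At most $C$ incident
rays end at a cone point, the directions $\bar\theta_j\pm\pi$ do not lie in
$\Sigma_v^0$, and distinct points of $\Sigma_v$ are at least $\delta/C$ apart.
\end{lemma}

\begin{proof}
Remove $\Sigma_v^0$ and $\Sigma_v^0\pm\pi$ from the circle of directions at $v$,
and let $I$ be one of the remaining intervals. The sequence of sides crossed by
an escaping ray is locally constant. Hence all rays $(v,\theta)$ with
$\theta\in I$ escape on the same sheet. If it is the upper one, their reversals
are incident rays of direction $\theta+c_I$ for a constant $c_I$. Let
$\mathcal E$ be the finite set of values of $\theta+c_I$ at the endpoints of
these intervals.

Choose $s$ such that $\dist(\vartheta',\mathcal E)\ge\delta/(2|\mathcal E|+2)$.
Then each $\bar\theta_j$ lies in one of the intervals $I$, at distance at least
$\delta/C$ from its endpoints, and each $I$ contains at most one $\bar\theta_j$.
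The differences of two directions $\bar\theta_j\pm\pi$ belong to a finite set
that depends only on $O$, so they are zero or at least $1/C$.
\end{proof}

In particular, no connection has an incident predecessor. We parametrise the
incident rays by $(t,\eta)\in\R^2$. Before the first reflection these are the
positively oriented Cartesian coordinates with $t=\omega'\cdot x$, and afterwards
$t$ continues as arc length. The incident rays that end at a cone point do so at
bounded values $(t_j,\eta_j)$.

\subsection{An integral equation for the amplitudes}

We use the steepest descent contour $\Gamma=\alpha(\R)$, oriented upwards, where
\[
\alpha(\tau)=i\tau-\arctan(\sinh\tau),\qquad
\sigma(\tau)=\sinh\tau\tanh\tau\ge\cosh\tau-1\ge\tau^2/2 .
\]
Functions on $\Gamma$ are identified with functions of $\tau$. On $\Gamma$ we
have $\cos\alpha=1+i\sigma$ and $\sin\alpha=-\sinh\tau+i\tanh\tau$, so that
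$|\sin\alpha|\le2\sqrt\sigma+\sigma$. By the addition theorem,
\begin{equation}\label{eq:cos}
|\cos(\alpha+z)-1-i\sigma|\le C|z|\big(|z|+\sqrt\sigma+\sigma\big)
\qquad(z\in\mathbb C,\ |z|\le1).
\end{equation}
Since $\re\alpha$ is $1$-Lipschitz, we also have
\begin{equation}\label{eq:dist}
|a+\alpha(\tau)-\alpha(\tau')|\ge(|a|+|\tau-\tau'|)/3\qquad(a,\tau,\tau'\in\R).
\end{equation}

Let $\gamma>0$ be a small constant, which is fixed in Appendix \ref{app:solve}
in terms of $O$. Put $k_0=\gamma^{-2}$. For $k\ge k_0$, let
$\delta=\gamma k^{-1/2}$, and take $s$ from Lemma \ref{lem:shift}. We work with
complex wavenumbers $\zeta$ in the half-disc
$\mathcal K=\{|\zeta-k|\le1,\ \im\zeta\ge0\}$. By \eqref{eq:cos}, there is an
absolute constant $C_1$ such that
\begin{equation}\label{eq:kernel}
\big|i\zeta(\cos(\alpha+z)-1)+k\sigma\big|\le C_1\gamma(1+k\sigma)
\le\tfrac14(1+k\sigma)\qquad(|z|\le4\delta).
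\end{equation}

Sommerfeld's kernel for the cone at $v$ is
\[
K_v(z)=\frac1{2i\Theta_v}\Big(\cot\frac{\pi(z-\pi)}{\Theta_v}
-\cot\frac{\pi(z+\pi)}{\Theta_v}\Big).
\]
It is $\Theta_v$-periodic. Its poles lie at $\pm\pi+\Theta_v\Z$ and have residues
$\pm1/(2\pi i)$, which cancel if the two families coincide. Moreover,
\begin{equation}\label{eq:K}
|K_v(z)|\le C\,\ee^{-2\pi|\im z|/\Theta_v}
\big(1+\dist(z,\{\pm\pi\}+\Theta_v\Z)^{-1}\big).
\end{equation}
Fix $\lambda\in(1/2,1)$ with $\lambda<2\pi/\Theta_v$ for all $v$.

The unknown is a family $f=(f_e)$, indexed by the connections, with
$\ee^{|\tau|}f_e\in L^2(\R)$. We write
$\|f\|_*=\sum_e\|\ee^{|\tau|}f_e\|_{L^1}$. With
$a_j=\exp(i\zeta(t_j\cos s+\eta_j\sin s))$, we define
\begin{equation}\label{eq:F}
F_v(z)=\sum_{e\text{ ends at }v}\int_\Gamma K_v(z-\bar\theta_e-\beta)f_e(\beta)\dd\beta
+\sum_{j\text{ ends at }v}a_jK_v(z-\bar\theta_j).
\end{equation}
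This function is holomorphic off the curves $\Gamma+\theta$ with
$\theta\in\Sigma_v$. Let $d(\theta)=\dist(\theta,\Sigma_v)$. If
$\theta_0\notin\Sigma_v$ is real and $\theta\in\mathbb C$ satisfies
$|\theta-\theta_0|\le d(\theta_0)/6$, then \eqref{eq:dist} and \eqref{eq:K} give
\begin{equation}\label{eq:Fbound}
\int_\R\ee^{\lambda|\tau|}\,|F_v(\theta+\alpha(\tau))|\dd\tau
\le C(1+\|f\|_*)\ln\frac2{d(\theta_0)} .
\end{equation}

For a ray $\rho$ with $\theta_\rho\in\Sigma^0_v$, let $F_\rho^\pm(\alpha)$ be the
limit of $F_v(\theta+\alpha)$ as $\theta\to\theta_\rho$ from the $\pm$ side. By
the Sokhotski--Plemelj theorem for $L^2$ densities on a smooth curve \cite{BK},
these limits exist in $L^2_{\mathrm{loc}}$. Their average is the principal value
of \eqref{eq:F}, and
\begin{equation}\label{eq:jump}
F_\rho^+-F_\rho^-=f_{p_-(\rho)}-f_{p_+(\rho)} .
\end{equation}
Terms with a missing predecessor are always understood to be zero. We put
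$m_e=\exp(\frac i2\zeta\ell_e\cos(\alpha+s))$ and require, for every
connection $e$, that
\begin{equation}\label{eq:system}
f_e=m_e^2\,g_e,\qquad\text{where}\quad g_e=F_e^++f_{p_+(e)}=F_e^-+f_{p_-(e)} .
\end{equation}
The two expressions for $g_e$ agree by \eqref{eq:jump}. One may think of $g_e$
as the angular spectrum of the wave that travels along $e$, and of $f_e$ as that
spectrum at the end of $e$.

\begin{proposition}\label{prop:solve}
If $\gamma$ is small enough, then \eqref{eq:system} has, for all $k\ge k_0$ and
$\zeta\in\mathcal K$, a solution with $\|f\|_*\le C$. It is the sum of a Neumann
series that converges geometrically, uniformly in $k$, $\zeta$ and $\omega$. It
is continuous in $\zeta\in\mathcal K$ and holomorphic in the interior of
$\mathcal K$.
\end{proposition}

\begin{proof}
See Appendix \ref{app:solve}.
\end{proof}

\subsection{The solution along characteristics}

\begin{theorem}\label{thm:rep}
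Assume (H), and let $k\ge k_0$ and $\omega$ be arbitrary. There are $J\le C$ open
convex polygons $T_j\subset\Omega$, possibly unbounded, such that the solution of
\eqref{eq:problem} is $u=\sum_{j=1}^J\mathbf 1_{T_j}u_j$ off their boundaries.
Each $u_j$ is either a plane wave of wavenumber $k$ and modulus one, or
\[
u_j=\ee^{ikr}A_j(r,\theta).
\]
In the second case, $(r,\theta)$ are polar coordinates about a point $v_j$ from a
finite set that depends only on $O$, and $\theta$ ranges on $T_j$ within an
interval $S_j$ of length less than $\pi/2$. For $0<r_0\le R$ and
$\theta_0\in\overline{S_j}$, the amplitude $A_j$ is holomorphic on the polydisc
\begin{equation}\label{eq:polydisc}
|r-r_0|\le r_0/4,\qquad
|\theta-\theta_0|\le\big(k^{-1/2}+\dist(\theta_0,\partial S_j)\big)/C,
\end{equation}
and satisfies there
\begin{equation}\label{eq:Abound}
|A_j|\le C\ln k,\qquad
|\partial_rA_j|+r_0^{-1}|\partial_\theta A_j|\le Ck^2r_0^{\lambda-1}.
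\end{equation}
The $T_j$, $v_j$, $S_j$ and the plane waves are found by tracing at most $C$ rays.
\end{theorem}

Since $R$ is arbitrary, we may and will use these bounds for all $r_0$ up to any
constant depending on $O$ and $R$.

\begin{proof}
Let $f$ be given by Proposition \ref{prop:solve}.

\emph{Step 1: Waves from the vertices.} Let $S$ be a component of the complement
of $\Sigma_v$. For $r>0$ and $\theta\in S$, put
\begin{equation}\label{eq:US}
U_S(r,\theta)=\int_\Gamma\ee^{i\zeta r\cos(\alpha+s)}F_v(\theta+\alpha)\dd\alpha .
\end{equation}
If $\theta_*\in S$ and $|\theta-\theta_*|\le3\delta$, then \eqref{eq:kernel} allows
us to shift the contour, which gives
\begin{equation}\label{eq:shifted}
U_S(r,\theta)=\int_\Gamma\ee^{i\zeta r\cos(\alpha+s+\theta_*-\theta)}
F_v(\theta_*+\alpha)\dd\alpha .
\end{equation}
The right-hand side is a superposition of plane waves, and it makes sense also
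for $\theta\notin S$. By Lemma \ref{lem:shift}, every $\theta\in\overline S$ is
within $\delta$ of some $\theta_*\in S$ with $d(\theta_*)\ge\delta/C$. Therefore
$U_S$ solves $(\Delta+\zeta^2)U_S=0$ and extends smoothly across the two boundary
rays of the sector. By \eqref{eq:kernel} and \eqref{eq:Fbound},
\begin{equation}\label{eq:decay}
|U_S(r,\theta)|\le C\ln k\cdot\ee^{r/4-r\im\zeta}.
\end{equation}

\emph{Step 2: Composition with the flow.} Map $(r,\theta)$ to the point at
distance $r$ on the ray $(v,\theta)$. This is a local isometry from the sector
$(0,\infty)\times S$ into $X^\circ$. Likewise, if $I$ is a component of the
complement of the $\eta_j$, the incident rays define a local isometry from the
strip $\R\times I$ into $X^\circ$. We call these sectors and strips
\emph{beams}. A sector carries the function $U_S$, and a strip carries
$\exp(i\zeta(t\cos s+\eta\sin s))$. Before the first reflection, the latter
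equals $\ee^{i\zeta\omega\cdot x}$.

All rays of a beam cross the same sides in the same order. These sides cut the
beam into at most $M+1$ convex pieces, and each piece is mapped isometrically
onto a polygon $T_j$ in one sheet. We transfer the carried functions to these
polygons, extend them by zero, and call their sum $U$. Finally, we set
$u_\zeta(x)=U(x^+)-U(x^-)$. This function has the asserted form, where the $v_j$
are images of vertices under at most $M$ reflections.

\emph{Step 3: The jumps cancel.} We claim that $(\Delta+\zeta^2)U=0$ on
$X^\circ$. Test against a function in $C_c^\infty(X^\circ)$ and apply Green's
formula on each beam. Only the boundary lines of the beams contribute.

The beam on the $\pm$ side of a connection $e$ continues along the $\pm$ side of
the ray $\rho$ with $p_\pm(\rho)=e$, and so on. The same holds for an incident
ray $j$. Along $j$ itself, the two adjacent strips carry the same function and
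their contributions cancel. What remains is supported on the rays $\rho$ with
$\theta_\rho\in\Sigma_v$. The $\pm$ side of such a ray is bordered precisely by
the beams on the $\pm$ side of $\rho,p_\pm(\rho),p_\pm^2(\rho),\dots$, a finite
list by Lemma \ref{lem:finite}. Let $V_\rho^\pm$ be the sum of the functions
carried by these beams. It suffices to show that $V_\rho^+$ and $V_\rho^-$ are
restrictions of one smooth function near $\rho$.

Let $S^\pm$ be the two sectors next to $\rho$. In polar coordinates about the
starting point of $\rho$, put
\[
w_\rho(\alpha)=\exp\big(i\zeta r\cos(\alpha+s+\theta_\rho-\theta)\big).
\]
Suppose first that $\theta_\rho\in\Sigma_v^0$. Letting $\theta_*\to\theta_\rho$ in
\eqref{eq:shifted} gives $U_{S^\pm}=\int_\Gamma w_\rho F_\rho^\pm\dd\alpha$. If
$e=p_\pm(\rho)$, then $w_e=m_e^2w_\rho$ on the $\pm$ side of $\rho$, because the
two origins differ by a translation of length $\ell_e$ along the common line.
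Induction along the chain of predecessors, with \eqref{eq:system}, now yields
\[
V_\rho^\pm=\int_\Gamma w_\rho\,\big(F_\rho^\pm+f_{p_\pm(\rho)}\big)\dd\alpha .
\]
These two functions agree by \eqref{eq:jump}.

If $\theta_\rho\notin\Sigma_v^0$, then the predecessors of $\rho$ are incident
rays, and $V_\rho^\pm=U_{S^\pm}+a_{p_\pm(\rho)}w_\rho(0)$. The only possible
singularity of $F_v$ on $\Gamma+\theta_\rho$ is a pole at $\theta_\rho$. The
residue theorem gives
$U_{S^+}-U_{S^-}=(a_{p_-(\rho)}-a_{p_+(\rho)})w_\rho(0)$, so again
$V_\rho^+=V_\rho^-$. This proves the claim. By elliptic regularity, $U$ is smooth
on $X^\circ$. Hence $u_\zeta$ is smooth up to the open sides and vanishes on
them.

\emph{Step 4: Identification.} Let $\im\zeta>1/2$. The first pieces of the strips
add up to $\ee^{i\zeta\omega\cdot x}$, except in the shadow of $O$. In that
shadow, $\omega\cdot x\ge|x|/2-C$. On all other pieces, either $r\ge|x|-C$, or
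$|\eta|\le C$ and $t\ge|x|-C$. Together with \eqref{eq:decay}, this shows that
$u_\zeta-\ee^{i\zeta\omega\cdot x}$ is bounded and decays exponentially.

A cutoff that removes a disc about a vertex can be chosen with Dirichlet energy
independent of the radius. Caccioppoli's inequality therefore gives
$u_\zeta-\ee^{i\zeta\omega\cdot x}\in H^1(\Omega)$. Since $\zeta^2$ is not real,
this function is the unique $H^1$ solution of the Helmholtz equation with
boundary values $-\ee^{i\zeta\omega\cdot x}$. That solution is holomorphic in
$\zeta$ for $\im\zeta>0$. By the limiting absorption principle \cite{Wilcox}, it
converges in $L^2_{\mathrm{loc}}$ to the outgoing solution as $\zeta\to k$. The
function $u_\zeta$ is holomorphic inside $\mathcal K$ and continuous on
$\mathcal K$. Hence $u_k=u$.

\emph{Step 5: The amplitudes.} Let $\zeta=k$ and $A=\ee^{-ikr}U_S$. We continue
$A$ to complex $\theta$ near $\theta_0\in\overline S$. If
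$d(\theta_0)\ge\delta/C$, we use \eqref{eq:US} for
$|\theta-\theta_0|\le d(\theta_0)/6$. Otherwise we use \eqref{eq:shifted} for
$|\theta-\theta_0|\le\delta$, with $\theta_*$ as in Step 1. In both cases
$A=\int_\Gamma\ee^{rZ}F\dd\alpha$, where
\[
|Z+k\sigma|\le\tfrac14(1+k\sigma),\qquad
\int_\R\ee^{\lambda|\tau|}|F|\dd\tau\le C\ln k .
\]
For $|r-r_0|\le r_0/2$ we have $|\arg r|\le\pi/6$, and so $\re(rZ)\le|r|/4$. Thus
$A$ is holomorphic and $|A|\le C\ln k$. Furthermore,
$|\ee^{rZ}-1|\le C(k|r|\ee^{|\tau|})^\lambda$. The number
$A^0=\int_\Gamma F\dd\alpha$ does not depend on $\theta$ or $\theta_*$, by
Cauchy's theorem. We obtain $|A-A^0|\le Ck|r|^\lambda$, and Cauchy's estimates on
the polydisc of half the size give \eqref{eq:Abound}.
\end{proof}

\section{Approximation of the Scattered Wave}\label{sec:main}

Theorem \ref{thm:rep} separates the oscillation from the geometry of the rays and
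from the amplitudes. We now approximate these three ingredients separately. In
the following theorems, $O$ satisfies (H), $k\ge k_0$, the direction $\omega$ is
arbitrary, $\eps\in(0,1)$, and $N=\ln(k/\eps)$.

\begin{theorem}[Hybrid spaces]\label{thm:hna}
There is a space $\mathcal V\subset L^2(\partial\Omega)$ with
\begin{itemize}
\item[(i)] $\dim\mathcal V\le CN^2$,
\item[(ii)] $\inf_{\psi\in\mathcal V}\|\partial_\nu u-\psi\|_{L^2(\partial\Omega)}\le\eps$,
where $\partial_\nu$ is the normal derivative.
\end{itemize}
It is the sum of at most $C$ spaces of the form
$\ee^{ik\varphi_j}\cdot(\text{piecewise polynomials})$, where $\varphi_j$ is
linear or equal to $|x-v_j|$. The phases and meshes are obtained by ray tracing,
without knowledge of $u$.
\end{theorem}

\begin{theorem}[ReLU networks]\label{thm:nn}
Extend $u$ by zero to $O$. There is a NN $\Phi$ with
\begin{itemize}
\item[(i)] $W(\Phi)\le CN^5$,
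\item[(ii)] $\|u-\mathrm R(\Phi)\|_{L^\infty(B_R)}\le\eps$.
\end{itemize}
\end{theorem}

\begin{theorem}[Computational cost]\label{thm:alg}
There is an algorithm, depending only on $O$ and $R$, that computes $u(x)$ with
error at most $\eps$ from $k$, $\omega$, $\eps$ and $x\in\Omega\cap B_R$. It uses
at most $CN^7$ arithmetic operations, comparisons and evaluations of elementary
functions on real numbers.
\end{theorem}

\begin{remark}
At fixed accuracy, Theorem \ref{thm:hna} gives $\mathcal O(\ln^2k)$ unknowns.
This is the count of \cite{HLM,CHLT}, now without their geometric restrictions.
If $O$ is a strictly star-shaped polygon, then the star-combined integral
operator is coercive on $L^2(\partial\Omega)$, uniformly in $k$, and has norm
$\mathcal O(k^{1/2})$ \cite{SCGS}. By C\'ea's lemma, the Galerkin solution then
also reaches the error $\eps$ with $\mathcal O(N^2)$ unknowns.
\end{remark}

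\begin{proof}[Proof of Theorem \ref{thm:hna}]
On a fixed side, with arc length $y$, we have almost everywhere
$\partial_\nu u=\sum_j\mathbf 1_{I_j}\partial_\nu u_j$, where $I_j$ is the
interval in which $\overline{T_j}$ meets the side. Each plane wave needs one
basis function. For the other terms, $\partial_\nu u_j=\ee^{ikr}B_j(y)$ with
\[
B_j=(\partial_\nu r)(ikA_j+\partial_rA_j)+(\partial_\nu\theta)\,\partial_\theta A_j .
\]
The distance of $v_j$ from the line containing the side takes finitely many
values, so it is either at least $1/C$ or zero.

In the first case, $r$, $\theta$ and their normal derivatives are holomorphic in
$y$ in a fixed neighbourhood of the side, and $|\theta'(y)|\ge1/C$ on the side.
Hence $\dist(\theta(y),\partial S_j)\ge\dist(y,\partial I_j)/C$. By
\eqref{eq:polydisc} and \eqref{eq:Abound}, $B_j$ is holomorphic and bounded by
$Ck^2$ on the disc about $y\in I_j$ of radius
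$(k^{-1/2}+\dist(y,\partial I_j))/C$. Lemma \ref{lem:graded}(i) with
$b=\lceil CN\rceil$ approximates $B_j$ with error $\eps/C$ from a space of
dimension $\mathcal O(N^2)$.

In the second case, $\theta$ is constant on $I_j$, $r$ is an arc length, and
$B_j=\pm r^{-1}\partial_\theta A_j$. This function is holomorphic and bounded by
$Ck^2r_0^{\lambda-1}$ for $|r-r_0|\le r_0/4$. Since $\lambda>1/2$, its $L^2$ norm
over $\{r\le2^{-b'}\}$ is at most $\eps/C$ for some $b'=\mathcal O(N)$. We
approximate it by zero there and use Lemma \ref{lem:graded}(i) on the rest of
$I_j$. Summing over $j$ and over the sides completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nn}]
The extended function $u$ is continuous away from the vertices. By
\eqref{eq:Abound}, $|\nabla u|\le Ck^2(1+\sum_j|x-v_j|^{\lambda-1})$ almost
everywhere on $B_{R+1}$. Integration along segments gives
\begin{equation}\label{eq:holder}
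|u(x)-u(x')|\le Ck^2|x-x'|^\lambda\qquad(x,x'\in B_{R+1}).
\end{equation}
Consider the lines that contain a side of $O$, an edge of some $T_j$, or a
boundary ray of one of the sectors $\theta\in S_j$. Let $J'\le C$ be their
number. Put $h=2^{-b}$ with $b=\lceil CN\rceil$, and call $x\in B_{R+1}$
\emph{good} if it has distance at least $h$ from all of these lines. We first
construct a NN that is accurate at good points.

At good points, $\mathbf 1_{T_j}$ is computed exactly by clipping a minimum of
affine functions. If $x\in T_j$ is good and $u_j=\ee^{ikr}A_j$, then $r\ge h$. We
compose the following networks.
\begin{itemize}
\item \emph{The characteristic map $x\mapsto(r,\theta)$.} Use Cartesian
coordinates centred at $v_j$ whose first axis bisects the sector. Then
$x_1\ge h/2$, $r=(x_1^2+x_2^2)^{1/2}$, and $\theta=\arctan(x_2/x_1)$ up to a
constant and a sign. Lemma \ref{lem:graded}(ii) with $q=1$ applies to the square
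root, the reciprocal and the arctangent on the intervals that occur. This takes
$\mathcal O(b^3)$ weights.
\item \emph{The oscillation $r\mapsto\ee^{ikr}$.} We have
$\cos t=\cos(\dist(t,2\pi\Z))$, and the sine is a shifted cosine. Lemma
\ref{lem:graded}(ii) on $[0,\pi]$ gives $\mathcal O(b^3)$ weights.
\item \emph{The amplitude $(r,\theta)\mapsto A_j$.} By Theorem \ref{thm:rep},
Lemma \ref{lem:graded}(ii) applies with $q=2$ on $[h,C]\times\overline{S_j}$.
This takes $\mathcal O(b^5)$ weights.
\end{itemize}
We clip the input of each network to its domain and the output to a bounded
range, and we multiply the last two outputs and $\mathbf 1_{T_j}$. On these
domains, all the exact maps are bounded by $2^{Cb}$ and have Lipschitz constants
at most $2^{Cb}$. Running each component with error $2^{-C'b}$, for a large
constant $C'$, therefore gives a total error below $\eps/(4J)$. Plane waves
need only the second network. The sum over $j$ is a NN $\Psi$ with
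$\mathcal O(N^5)$ weights and error at most $\eps/4$ at good points.

We remove the remaining points by a median, as in \cite{LSYZ}. Choose a unit
vector $\xi$ that forms an angle of at least $\pi/(2J')$ with each of the lines.
For $x\in B_R$, consider the points $x+3J'hl\,\xi$ with $l=0,\dots,2J'$. Each line
is within distance $h$ of at most one of them, so the majority are good. By
\eqref{eq:holder}, the values of $u$ at all these points differ from $u(x)$ by at
most $\eps/4$ if the constant in $b$ is large enough. Let $\Phi$ return the
medians of the real and of the imaginary parts of $\mathrm R(\Psi)$ at these
points. Each median has error at most $\eps/2$, and $W(\Phi)\le CN^5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
The connections, the sets $\Sigma_v^0$ and the set $\mathcal E$ depend only on
$O$. From them, $s$, the $T_j$ and the plane waves are found in a bounded number
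of operations. By \eqref{eq:holder} we may move $x$ slightly so that it lies on
no $\partial T_j$. It remains to evaluate a bounded number of the functions
$U_S$ at points with $r\le C$. This is Proposition \ref{prop:quad} in Appendix
\ref{app:quad}.
\end{proof}

\section{Extensions}\label{sec:ext}

We close with some variants and with the limits of the method.
\begin{itemize}
\item \emph{Sound-hard obstacles:} The function $U$ does not depend on the
boundary condition. The sum $U(x^+)+U(x^-)$ has vanishing normal derivative, so
the construction also gives the representation of Theorem \ref{thm:rep} for the
Neumann problem.
\item \emph{Dependence on the obstacle:} The constants $C$ and $k_0$ depend on
$O$. Our estimates deteriorate when $M$ is large, or when connections are nearly
but not exactly aligned. We have not quantified this. The range $k<k_0$ is not
covered by our theorems; there, standard methods do not suffer from oscillation.
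\item \emph{Trapping:} If (H) fails, for instance between two parallel sides that
face each other, there can be infinitely many connections and infinitely many
beams through a point. We make no claim in that case.
\item \emph{Other scatterers:} The proof relies on the fact that diffraction
occurs only at finitely many points. Polyhedra and penetrable polygons would
require further ideas.
\end{itemize}

\appendix

\section{Proof of Proposition \ref{prop:solve}}\label{app:solve}

Until $\gamma$ is fixed, the constants in this proof do not depend on it. Let
$\mathcal H=\bigoplus_eL^2(\R)$.

\emph{Step 1: The singular part.} Averaging the two expressions for $g_e$, we
write \eqref{eq:system} as $f=m^2g$ and $g=g^{(0)}+\mathcal Sf$. If $e$ starts at
$v$, then
\begin{align}
g^{(0)}_e(\tau)&=\sum_{j\text{ ends at }v}a_jK_v(\theta_e-\bar\theta_j+\alpha(\tau)),\nonumber\\
(\mathcal Sf)_e(\tau)&=\tfrac12\big(f_{p_+(e)}+f_{p_-(e)}\big)(\tau)
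+\sum_{e'\text{ ends at }v}\mathrm{p.v.}\!\int_\R\kappa_{ee'}(\tau,\tau')f_{e'}(\tau')\dd\tau',
\label{eq:S}\\
\kappa_{ee'}(\tau,\tau')&=K_v\big(\theta_e-\bar\theta_{e'}+\alpha(\tau)-\alpha(\tau')\big)\,
\alpha'(\tau').\nonumber
\end{align}
The numbers $\theta_e-\bar\theta_{e'}$ form a finite set. By \eqref{eq:dist}, the
argument of $K_v$ can approach a pole only if $e'=p_\pm(e)$, and that pole has
residue $\mp1/(2\pi i)$. Since $\alpha''$ is bounded and
$|\alpha(\tau)-\alpha(\tau')|\ge|\tau-\tau'|$, the function
\[
\frac{\alpha'(\tau')}{\alpha(\tau)-\alpha(\tau')}-\frac1{\tau-\tau'}
\]
is bounded. Hence $\mathcal S=\mathcal P+\mathcal R$, where $\mathcal R$ is an
integral operator with kernel bounded by $C$, and
\[
(\mathcal Pf)_e=\tfrac12(I-H)f_{p_+(e)}+\tfrac12(I+H)f_{p_-(e)},\qquad
H\phi(\tau)=\frac1{\pi i}\,\mathrm{p.v.}\!\int_\R\frac{\phi(\tau')}{\tau-\tau'}\dd\tau' .
\]

The operators $\frac12(I\pm H)$ are complementary orthogonal projections on
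$L^2(\R)$, and $p_\pm$ are injective. It follows that $\|\mathcal P\|\le1$. Let
$D$ multiply each component by a constant. When $(D\mathcal PD)^n$ is expanded,
every term that contains both projections vanishes. The other terms require a
chain of $n$ predecessors of the same sign. So Lemma \ref{lem:finite} gives
\begin{equation}\label{eq:nil}
(D\mathcal PD)^n=0 .
\end{equation}

\emph{Step 2: A model operator.} Take $D_e=\ee^{i\zeta\ell_e/2}$, so that
$|D_e|\le1$. Let $\mu_e=\ee^{-k\ell_e\sigma/2}\in(0,1]$ and
$\mathcal T_0=\mu D\mathcal PD\mu$. We claim that
\begin{equation}\label{eq:gap}
\|\mathcal T_0^n\|^2\le\frac{4n^2}{4n^2+1}.
\end{equation}
Let $\|\phi\|=1$ and $\Delta_0=1-\|\mathcal T_0^n\phi\|^2$. All factors of
$\mathcal T_0^n$ are contractions. Therefore each of the $2n$ intermediate
vectors $\psi$ to which $\mu$ is applied satisfies
$\|\psi\|^2-\|\mu\psi\|^2\le\Delta_0$. Since $(1-\mu)^2\le1-\mu^2$, this implies
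$\|\psi-\mu\psi\|\le\sqrt{\Delta_0}$. We delete the factors $\mu$ one at a time,
beginning with the one applied last. By \eqref{eq:nil},
\[
\|\mathcal T_0^n\phi\|=\|\mathcal T_0^n\phi-(D\mathcal PD)^n\phi\|\le2n\sqrt{\Delta_0}.
\]
Squaring and inserting the definition of $\Delta_0$ gives \eqref{eq:gap}.

\emph{Step 3: Perturbation.} With $\phi=mg$ and $f=m\phi$, the system becomes
\[
\phi=\mathcal T\phi+mg^{(0)},\qquad\mathcal T=m(\mathcal P+\mathcal R)m .
\]
Estimate \eqref{eq:kernel} yields
\[
|m_e-D_e\mu_e|\le C\gamma,\qquad |m_e|\le C\ee^{-k\ell_e\sigma/4},\qquad
\|\ee^{|\tau|}m_e\|_{L^2}\le Ck^{-1/4}.
\]
The Hilbert--Schmidt norm of $m\mathcal Rm$ is thus at most
$Ck^{-1/2}\le C\gamma$, and $\|\mathcal T-\mathcal T_0\|\le C\gamma$. We now fix
$\gamma$ so small that \eqref{eq:gap} implies $\|\mathcal T^n\|\le q_0$ for a
constant $q_0<1$ depending only on $O$.

By Lemma \ref{lem:shift}, \eqref{eq:dist} and \eqref{eq:K}, we have
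$\|g^{(0)}\|_{\mathcal H}\le C\delta^{-1/2}\le Ck^{1/4}$. Hence
$\phi=\sum_{l\ge0}\mathcal T^l(mg^{(0)})$ converges, and the Cauchy--Schwarz
inequality gives
\begin{equation}\label{eq:geom}
\|m\,\mathcal T^l(mg^{(0)})\|_*\le Cq_0^{l/n}.
\end{equation}
Thus $f=m\phi$ solves \eqref{eq:system} and $\|f\|_*\le C$. Each term of the
series is continuous on $\mathcal K$ and holomorphic in its interior, and the
convergence is uniform. \qed

\section{Quadrature for the amplitudes}\label{app:quad}

\begin{proposition}\label{prop:quad}
Let $\zeta=k$, $0<r\le C$ and $\theta\in S$. Then $U_S(r,\theta)$ can be computed
with error $\eps/C$ in $\mathcal O(N^7)$ operations.
\end{proposition}

We use the following bound \cite[Theorem 5.1]{TW}. Let $\Psi$ be holomorphic for
$|\im y|<a$, tend to zero uniformly at infinity, and have $L^1$ norm at most $B$
on each horizontal line. Then the trapezoidal sum on a grid of spacing $h$
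differs from $\int_\R\Psi$ by at most $2B/(\ee^{2\pi a/h}-1)$.

\begin{proof}
\emph{Step 1: Truncation.} We have $f=\sum_lm^2g^{(l)}$ with
$g^{(l+1)}=\mathcal S(m^2g^{(l)})$. By \eqref{eq:geom} and \eqref{eq:Fbound}, it
suffices to keep the terms with $l\le l_0=\lceil CN\rceil$.

\emph{Step 2: Analyticity of the iterates.} Let $a=\delta/C$ with a large
constant $C$. On the strip $|\im\tau|\le a$, the function $g^{(0)}$ is holomorphic
and bounded by $C/\delta$. By \eqref{eq:kernel}, also
$|m_e^2|\le C\ee^{-k(\re\tau)^2/C}$ there. By \eqref{eq:dist} and \eqref{eq:K},
the function $(\tau-\tau')\kappa_{ee'}(\tau,\tau')$ is holomorphic and bounded
when $|\im\tau|,|\im\tau'|\le1/C$. For holomorphic $f_{e'}$, the principal value
in \eqref{eq:S} equals $\frac12\int_\R\Psi(\tau,y)\dd y$, where
\[
\Psi(\tau,y)=\kappa_{ee'}(\tau,\tau+y)f_{e'}(\tau+y)
+\kappa_{ee'}(\tau,\tau-y)f_{e'}(\tau-y)
\]
has no pole at $y=0$. This formula continues $\mathcal Sf$ to complex $\tau$.

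We bound $\Psi$ near $y=0$ by Cauchy's estimate. Each application of
$\mathcal Sm^2$ then multiplies the supremum by at most $Cl_0/a$, if we reduce
the half-width of the strip by $a/(2l_0)$. Consequently, all $g^{(l)}$ with
$l\le l_0$ are holomorphic for $|\im\tau|\le a/2$ and bounded there by
$2^{CN^2}$.

\emph{Step 3: Discretisation.} Let $L$ be a large constant; below, $C$ does not
depend on $L$. Put $h=a/(LN^2)$ and take the nodes $\tau_p=ph$ with
$|\tau_p|\le LNk^{-1/2}$. There are $\mathcal O(N^3)$ of them. At a node, we
evaluate $\int_\R\Psi\dd y$ by the trapezoidal rule on the odd multiples of $h$,
omitting all values of $f_{e'}$ outside the set of nodes.

Applied to the exact iterates, this rule has error at most $2^{CN^2-LN^2/C}$, by
Step 2 and the decay of $m_e^2$. The discrete version of $\mathcal Sm^2$ has norm
at most $CLN$ in the maximum norm, since $|\kappa_{ee'}|\le C/|\tau-\tau'|$.
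Errors therefore grow by at most $(CLN)^{l_0}$ during the iteration. For large
$L$, we obtain the truncated $f$ at all nodes with error $2^{-LN^2/C}$. The cost
is $\mathcal O(l_0N^6)=\mathcal O(N^7)$.

\emph{Step 4: Evaluation.} Use \eqref{eq:shifted} with
$|\theta_*-\theta|\le\delta$ and $d(\theta_*)\ge\delta/C$. If the constant in $a$
is large enough, the integrands in \eqref{eq:F} are holomorphic in the strip of
Step 2. The trapezoidal rule on the nodes thus gives $F_v(\theta_*+\alpha(\tau))$
with error $2^{-LN^2/C}\ee^{-|\tau|/2}$. We are left with a linear combination,
with coefficients at most $2^{CN^2}$, of $\mathcal O(N^3)$ integrals
\[
\int_\R\ee^{ikr(\cos(\alpha(\tau)+s+\theta_*-\theta)-1)}\,
K_v\big(\theta'+\alpha(\tau)-\alpha(\tau_p)\big)\,\alpha'(\tau)\dd\tau .
\]
Here $\theta'$ is real and has distance at least $\delta/C$ from the poles of
$K_v$.

By \eqref{eq:cos}, \eqref{eq:dist} and \eqref{eq:K}, the integrand is holomorphic
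on the disc about each real $\tau$ of radius
\[
\min\{1,\ \delta+|\tau|,\ \delta+|\tau-\tau_p|\}/C,
\]
and is bounded there by $C\delta^{-1}\ee^{-|\tau-\tau_p|/2}$. We restrict the
integral to $|\tau-\tau_p|\le CN^2$ and split this range into $\mathcal O(N^2)$
intervals, graded geometrically towards $0$ and $\tau_p$. Interpolatory
quadrature at $\mathcal O(N^2)$ Chebyshev points on each interval makes the
error of the linear combination smaller than $\eps/C$. This step also costs
$\mathcal O(N^7)$ operations.
\end{proof}

\end{document}
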